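\documentclass{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[A characterization of removable sets]{A characterization of removable sets for continuous Sobolev functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the compact subsets of $\R^n$ that are removable for continuous $W^{1,p}$ functions, for every $1\leq p<\infty$. A set is removable if and only if it carries a finite measure whose compact null sets are removable for \emph{all} $W^{1,p}$ functions. If there is no such measure, then the set contains a Cantor family of pairwise disjoint non-removable sets. Together with the recently announced equivalence of conformal and Sobolev removability, this shows that a planar set is conformally removable if and only if it does not contain uncountably many disjoint compact sets outside the class NED of Ahlfors and Beurling.
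\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
The subject of this paper is the removability of compact sets for continuous Sobolev functions. We assume throughout that $n\geq 2$ and $1\leq p<\infty$.

\begin{definition}
A compact set $K\subset\R^n$ is \textit{$W^{1,p}$-removable} if each continuous function $f\colon\R^n\to\R$ with $f\in W^{1,p}(\R^n\setminus K)$ belongs to $W^{1,p}(\R^n)$.
\end{definition}

Much of the interest in this notion comes from the plane. A compact set $K\subset\C$ is \textit{conformally removable} if the only homeomorphisms of $\C$ that are conformal off $K$ are the affine maps. This property yields rigidity in Complex Dynamics and uniqueness in conformal welding, and it follows from $W^{1,2}$-removability; see the survey \cite{Yo}.

Dropping the continuity assumption leads to a much smaller class of sets.

\begin{definition}
A compact set $E\subset\R^n$ is \textit{$p$-negligible} if it has Lebesgue measure zero and $W^{1,p}(\R^n\setminus E)=W^{1,p}(\R^n)$.
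\end{definition}

These sets are classical. They were described through condenser capacities by Hedberg \cite{He} and Vodop'yanov--Gol'dshtein \cite{VG}, and through Poincar\'e inequalities by Koskela \cite{Ko}. The $n$-negligible sets are exactly the compact \textit{NED sets}, that is, the sets that are negligible for extremal distances \cite{VG}. In the plane, Ahlfors and Beurling \cite{AB} proved that $E$ is NED if and only if every conformal embedding of $\C\setminus E$ is a M\"obius transformation. A segment in the plane is removable, but it is not negligible.

There are two basic results on removability. The first goes back to Besicovitch \cite{Be}: sets of $\sigma$-finite Hausdorff measure $\mathcal H^{n-1}$ are removable. The second is that $A\times[0,1]$ is non-removable whenever $A\subset\R$ is compact and uncountable. Here one averages the jumps across the segments $\{a\}\times[0,1]$ against a measure without atoms; see Carleson \cite{Ca}, and Wu \cite{Wu} for more general products.

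Later results look rather different. Jones and Smirnov \cite{JS} proved that boundaries of H\"older domains are $W^{1,n}$-removable. Ntalampekos \cite{NtaDetour} proved that detour sets with uniformly H\"older complementary components, such as the Sierpi\'nski gasket, are $W^{1,p}$-removable for $p>n$. All these sets may have dimension larger than $n-1$. In the other direction, Kaufman's graphs \cite{Ka}, Bishop's flexible curves \cite{Bi}, and the gasket \cite{NtaGasket} are non-removable for $W^{1,2}$. None of them contains uncountably many disjoint non-degenerate continua, and each required its own construction. One may ask whether the two basic results are nevertheless behind all cases.

\begin{question}\label{Q1}
Is every removable set $\sigma$-finite for some measure that can take over the role of $\mathcal H^{n-1}$?
\end{question}

\begin{question}\label{Q2}
Does every non-removable set contain an analogue of the family of segments $\{a\}\times[0,1]$, $a\in A$?
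\end{question}

The strongest general result so far is very recent and concerns the exponent $p=n$. Ntalampekos \cite[Theorem 1.1]{NtaNew} proved that $K$ is $W^{1,n}$-removable if and only if it is \textit{CNED}. This means that the conformal modulus of the curves joining two disjoint continua does not change if one keeps only the curves that meet $K$ in a countable set. He also proved that a set that is not $W^{1,n}$-removable has a totally disconnected compact subset with the same property \cite[Corollary 1.4]{NtaNew}. He combined these results with the following theorem, announced by OpenAI, which we state as it is quoted in \cite[Section 1.3]{NtaNew}.

\begin{theorem}[{\cite[Theorem 5.1]{Op}}]\label{Thm OpenAI}
A totally disconnected compact set in $\C$ that is conformally removable is $W^{1,2}$-removable.
\end{theorem}

It follows that conformal removability and $W^{1,2}$-removability coincide, and that every conformally non-removable set has a totally disconnected non-removable subset \cite[Theorems 1.5 and 1.6]{NtaNew}. The latter answers a question of Bishop \cite{Bi}.

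\subsection{Main result}
We answer Questions \ref{Q1} and \ref{Q2} affirmatively, for all exponents and without any assumption on the set. The relevant property of $\mathcal H^{n-1}$ turns out to be the following.

\begin{definition}
A finite Borel measure $\mu$ on a compact set $K\subset\R^n$ is a \textit{$p$-control measure} for $K$ if every compact set $E\subset K$ with $\mu(E)=0$ is $p$-negligible.
\end{definition}

\begin{theorem}[Main Theorem]\label{Thm main}
For a compact set $K\subset\R^n$ the following are equivalent.
\begin{enumerate}[\upshape(i)]
\item $K$ is $W^{1,p}$-removable.
\item $K$ has a $p$-control measure.
\item There is a finite Borel measure $\mu$ on $K$ such that each $f\colon\R^n\to\R$ that lies in $W^{1,p}(\R^n\setminus K)$, and whose discontinuities form a $\mu$-null subset of $K$, belongs to $W^{1,p}(\R^n)$.
\item Every family of pairwise disjoint compact subsets of $K$ that are not $p$-negligible is countable.
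\item For every continuous $g\colon K\to\R$, all but countably many level sets of $g$ are $p$-negligible.
\end{enumerate}
If $p\leq n$, then the measure in \textup{(ii)} can be chosen without atoms.
\end{theorem}

Thus the theorem of Besicovitch becomes a necessary and sufficient condition once the measure is allowed to depend on the set. When the conditions fail, they fail in a strong form. We write $\Sigma=\{0,1\}^{\N}$ for the Cantor set.

\begin{theorem}\label{Thm fibers}
Suppose that a compact set $K\subset\R^n$ is not $W^{1,p}$-removable, or that it has positive Lebesgue measure. Then there exist a totally disconnected compact set $X\subset K$ of Lebesgue measure zero and a continuous surjection $\pi\colon X\to\Sigma$, none of whose fibers is $W^{1,p}$-removable.
\end{theorem}

In particular, $K$ contains continuum many disjoint non-removable sets, and all but countably many of them are null for any prescribed finite measure. That sets of positive measure are non-removable was asked in \cite{NtaDetour} and proved in \cite{NtaGasket}.

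The Main Theorem is derived from Theorem \ref{Thm fibers} and from an approximation result that holds for every compact set, removable or not.

\begin{theorem}\label{Thm approx}
Let $K\subset\R^n$ be compact and $\Omega=\R^n\setminus K$. There is a finite Borel measure $\mu$ on $K$ such that the following three subsets of $W^{1,p}(\Omega)$ have the same closure:
\begin{enumerate}[\upshape(a)]
\item the functions that extend continuously to $\R^n$;
\item the functions that have an extension to $\R^n$ whose discontinuities form a $\mu$-null subset of $K$;
\item the functions that extend to an element of $W^{1,p}(\R^n\setminus E)$, for some compact set $E\subset K$ with $\mu(E)=0$.
\end{enumerate}
\end{theorem}

In the plane we obtain a description of conformal removability in terms of the class of Ahlfors and Beurling.

\begin{corollary}\label{Cor conformal}
For a compact set $K\subset\C$ the following are equivalent.
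\begin{enumerate}[\upshape(i)]
\item $K$ is conformally removable.
\item There is a finite Borel measure on $K$ without atoms, all of whose compact null sets are NED.
\item $K$ does not contain uncountably many pairwise disjoint compact sets that are not NED.
\end{enumerate}
If these conditions fail, then $K$ contains continuum many pairwise disjoint, totally disconnected, conformally non-removable compact sets of area zero.
\end{corollary}

The necessity of (ii) and (iii) for conformal removability, and the last assertion, rely on Theorem \ref{Thm OpenAI}, whose proof we have not checked. Nothing else in the paper depends on \cite{Op} or \cite{NtaNew}.

The proofs have two ingredients, and neither uses curve families. The first is a splitting lemma. By combining a partition of unity in the domain with staircase functions in the range, we move the singularities of a continuous function onto any one of several disjoint subsets of $K$, at an arbitrarily small cost in energy. The second is a separation argument. It shows that if the discontinuities of a function can be moved off every measure, then they can be averaged out altogether.

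Several ideas have antecedents. The averaging of discontinuities is the device of \cite{Ca,Wu} mentioned above. The comparison between a countable chain condition and control by a measure comes from the theory of capacities; see Mokobodzki \cite{Mo} and Kechris--Louveau--Woodin \cite{KLW}. Theorem \ref{Thm fibers} is analogous to a theorem of Davies \cite{Da} on sets of non-$\sigma$-finite Hausdorff measure.

\subsection{Organization of the paper}
Section \ref{Sec notation} fixes the notation, and Section \ref{Sec negligible} collects some properties of negligible sets. The splitting lemma is proved in Section \ref{Sec splitting}, and the measure is constructed in Section \ref{Sec measure}. In Section \ref{Sec main} we prove the results stated above. Section \ref{Sec examples} contains examples, including an explicit control measure for the Sierpi\'nski gasket. We end with some remarks in Section \ref{Sec concluding}.

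\section{Notation and Terminology}\label{Sec notation}

Lebesgue measure is denoted by $m_n$ and the norm of $L^p(\R^n)$ by $\|\cdot\|_p$. For an open set $U\subset\R^n$ we put
\[
\|f\|_{W^{1,p}(U)}=\|f\|_{L^p(U)}+\|\nabla f\|_{L^p(U)}.
\]
Measures are non-negative Borel measures unless we call them signed, and the zero measure is allowed. Finite sets count as countable.

If $K$ is compact and $f\in W^{1,p}(\R^n\setminus K)$, then $\nabla_Kf$ is the vector field that equals $\nabla f$ off $K$ and $0$ on $K$. The \textit{truncations} of $f$ are the functions $\max\{-M,\min\{f,M\}\}$, $M>0$. We use the following standard facts.
\begin{enumerate}[(S1)]
\item $W^{1,p}(U)$ is a separable Banach space, and the truncations of $f\in W^{1,p}(U)$ converge to $f$ in this space.
\item $C^\infty(U)\cap W^{1,p}(U)$ is dense in $W^{1,p}(U)$ \cite{MS}.
\item If $K$ is compact and $m_n(K)=0$, then restriction identifies $W^{1,p}(\R^n)$ isometrically with a closed subspace of $W^{1,p}(\R^n\setminus K)$.
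\end{enumerate}

For a bounded function $v\colon\R^n\to\R$ we define
\[
v^*(x)=\lim_{r\to0}\sup_{B(x,r)}v,\qquad v_*(x)=\lim_{r\to0}\inf_{B(x,r)}v,\qquad \osc v=v^*-v_*.
\]
The functions $v^*$, $-v_*$ and $\osc v$ are upper semicontinuous, and their values at each point depend convexly on $v$. The function $\osc v$ vanishes precisely at the points where $v$ is continuous.

\section{Negligible sets}\label{Sec negligible}

It is clear from the definitions that $p$-negligible sets are $W^{1,p}$-removable, and that both properties pass to compact subsets. A compact set $E$ with $\mathcal H^{n-1}(E)=0$ is $p$-negligible, because almost every line parallel to a coordinate axis misses $E$. The next fact is also well known, and we include the short proof.

\begin{lemma}\label{Lem continuum}
A non-degenerate continuum $E\subset\C$ is not $p$-negligible.
\end{lemma}
\begin{proof}
Suppose that it is, and fix distinct points $a,b\in E$. Since $E$ is connected, $\arg\frac{z-a}{z-b}$ has a smooth branch $\theta$ on $\C\setminus E$. Its gradient is the restriction of a smooth vector field $V$ on $G=\C\setminus\{a,b\}$, which has circulation $2\pi$ around $a$.

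Let $\theta_M$ be a truncation of $\theta$ and $\phi\in C_c^\infty(G)$. Then $\phi\theta_M$ lies in $W^{1,p}(\C\setminus E)=W^{1,p}(\C)$. Hence $\theta_M\in W^{1,p}_{\mathrm{loc}}(G)$, and $|\nabla\theta_M|\leq|V|$ a.e. The truncations are therefore locally Lipschitz in $G$, uniformly in $M$. It follows that $\theta$ extends to a locally Lipschitz function on $G$ with gradient $V$. This is impossible, since $V$ has non-zero circulation.
\end{proof}

\begin{prop}\label{Prop atoms}
Let $p\leq n$. If $\mu$ is a $p$-control measure for $K$, then so is the non-atomic part $\mu_c$ of $\mu$.
\end{prop}
\begin{proof}
Let $x_1,x_2,\dots$ be the atoms of $\mu$, and let $\varepsilon>0$. Since $p\leq n$, there are functions $\zeta_i\in W^{1,p}(\R^n)$ with values in $[0,1]$ and norm less than $2^{-i}\varepsilon$, such that $\zeta_i=1$ in a ball around $x_i$. Let $O$ be the union of these balls and $\zeta=\min\{1,\sum_i\zeta_i\}$. Then $\zeta=1$ on $O$, $\|\zeta\|_{W^{1,p}(\R^n)}\leq\varepsilon$, and $m_n(O)\leq\varepsilon^p$.

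Let $E\subset K$ be compact with $\mu_c(E)=0$. The compact set $E\setminus O$ is $\mu$-null, hence $p$-negligible. In particular $m_n(E)\leq\varepsilon^p$, and so $m_n(E)=0$.

Now let $f\in W^{1,p}(\R^n\setminus E)$ be bounded. The function $(1-\zeta)f$ vanishes on $O$, so it lies in $W^{1,p}(\R^n\setminus(E\setminus O))=W^{1,p}(\R^n)$. Moreover,
\[
\|\zeta f\|_{W^{1,p}(\R^n\setminus E)}\leq\varepsilon\|f\|_\infty+\|\zeta\nabla_Ef\|_p,
\]
which tends to $0$ with $\varepsilon$, by dominated convergence. Thus $f\in W^{1,p}(\R^n)$ by (S3). Unbounded functions are handled by (S1) and (S3).
\end{proof}

\section{Splitting the singular set}\label{Sec splitting}

A \textit{pair} $(f,K)$ consists of a compact set $K\subset\R^n$, possibly empty, and a continuous function $f\colon\R^n\to\R$ that lies in $W^{1,p}(\R^n\setminus K)$. Note that $f\in L^p(\R^n)$. For two pairs we set
\[
d\big((f,K),(g,E)\big)=\|f-g\|_\infty+\|f-g\|_p+\|\nabla_Kf-\nabla_Eg\|_p.
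\]

\begin{lemma}\label{Lem splitting}
Let $(f,K)$ be a pair, $N\in\N$, and $\varepsilon>0$. There exist pairs $(f_j,K_j)$, $j=1,\dots,N$, such that
\begin{enumerate}[\upshape(i)]
\item $K_1,\dots,K_N$ are pairwise disjoint subsets of $K$,
\item every component of $K_j$ has diameter less than $\varepsilon$, and
\item $d\big((f_j,K_j),(f,K)\big)<\varepsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $K\neq\emptyset$. We make four choices, and their order is essential.

First, choose non-negative functions $\psi_1,\dots,\psi_m\in C_c^\infty(\R^n)$, with supports of diameter less than $\varepsilon$, whose sum equals $1$ on an open set $V\supset K$.

Second, for $1\leq j\leq N$ and $1\leq l\leq m$ choose smooth $1$-periodic functions $\beta_{jl}\colon\R\to[0,\infty)$ with $\int_0^1\beta_{jl}=1$ and with pairwise disjoint supports. Let $M\geq1$ be a common upper bound for them.

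Third, choose an open set $U$ with $K\subset U\subset V$ and
\begin{equation}\label{Eq tail}
M\|\nabla f\|_{L^p(U\setminus K)}<\varepsilon/2.
\end{equation}
This is possible because $p<\infty$ and the sets $U\setminus K$ decrease to the empty set as $U$ shrinks to $K$. Take $\chi\in C_c^\infty(U)$ with $0\leq\chi\leq1$ and $\chi=1$ near $K$. Put $\eta_l=\chi\psi_l$, so that $\sum_l\eta_l=\chi$.

Finally, choose $\delta>0$ so that
\begin{equation}\label{Eq delta}
\delta\Big(1+\|\chi\|_p+\sum_l\|\nabla\eta_l\|_p\Big)<\varepsilon/2.
\end{equation}

Consider the staircase functions and the closed sets
\[
\phi_{jl}(t)=\int_0^t\beta_{jl}(s/\delta)\,ds,\qquad I_{jl}=\delta\cdot\supp\beta_{jl}.
\]
The sets $I_{jl}$ are pairwise disjoint, $\phi_{jl}$ is locally constant off $I_{jl}$, and $0\leq\phi_{jl}'\leq M$. Since $\phi_{jl}$ is non-decreasing and fixes each point of $\delta\Z$, we have $|\phi_{jl}(t)-t|\leq\delta$ for all $t$. We define
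\[
f_j=f+\sum_l\eta_l\cdot\big(\phi_{jl}(f)-f\big),\qquad K_j=\bigcup_l\big(K\cap\supp\psi_l\cap f^{-1}(I_{jl})\big).
\]
The $Nm$ sets $K\cap\supp\psi_l\cap f^{-1}(I_{jl})$ are compact and pairwise disjoint, and their diameters are less than $\varepsilon$. This gives (i) and (ii). The function $f_j$ is continuous, and $|f_j-f|\leq\delta\chi$.

In $\R^n\setminus K$ the chain rule shows that $f_j$ is locally in $W^{1,p}$, with
\[
\nabla f_j-\nabla f=\sum_l\eta_l\big(\phi_{jl}'(f)-1\big)\nabla f+\sum_l\big(\phi_{jl}(f)-f\big)\nabla\eta_l.
\]
Hence
\begin{equation}\label{Eq off}
|\nabla f_j-\nabla f|\leq M\chi|\nabla f|+\delta\sum_l|\nabla\eta_l|\qquad\text{a.e.\ in }\R^n\setminus K.
\end{equation}

Next, let $x\in K\setminus K_j$. Near $x$ we have $\sum_l\eta_l=1$, so $f_j=\sum_l\eta_l\,\phi_{jl}(f)$ there. For each $l$, either $x\notin\supp\psi_l$ or $f(x)\notin I_{jl}$. In the first case $\eta_l$ vanishes near $x$. In the second case $\phi_{jl}(f)$ is constant near $x$, by the continuity of $f$. Therefore $f_j$ is smooth near $x$. As $\sum_l\nabla\eta_l(x)=0$, we obtain
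\begin{equation}\label{Eq on}
|\nabla f_j(x)|=\Big|\sum_l\big(\phi_{jl}(f(x))-f(x)\big)\nabla\eta_l(x)\Big|\leq\delta\sum_l|\nabla\eta_l(x)|.
\end{equation}

We have shown that $f_j\in W^{1,p}_{\mathrm{loc}}(\R^n\setminus K_j)$. On $K_j$ both $\nabla_{K_j}f_j$ and $\nabla_Kf$ vanish, so \eqref{Eq off} and \eqref{Eq on} give
\[
\|\nabla_{K_j}f_j-\nabla_Kf\|_p\leq M\|\nabla f\|_{L^p(U\setminus K)}+\delta\sum_l\|\nabla\eta_l\|_p.
\]
Thus $(f_j,K_j)$ is a pair, and (iii) follows from \eqref{Eq tail} and \eqref{Eq delta}.
\end{proof}

\begin{prop}\label{Prop Cantor}
Let $(f,K)$ be a pair and $\varepsilon>0$. There exist a totally disconnected compact set $X\subset K$ with $m_n(X)=0$ and a continuous map $\pi\colon X\to\Sigma$ with the following property. For each $\sigma\in\Sigma$ the fiber $X_\sigma=\pi^{-1}(\sigma)$ is part of a pair $(f_\sigma,X_\sigma)$ with
\[
d\big((f_\sigma,X_\sigma),(f,K)\big)\leq\varepsilon.
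\]
\end{prop}
\begin{proof}
We attach a pair $(f_w,K_w)$ to each finite binary word $w$, starting with $(f,K)$ for the empty word. If $w$ has length $k-1$, we apply Lemma \ref{Lem splitting} to $(f_w,K_w)$ with $N=4$ and with $2^{-k}\varepsilon$ in place of $\varepsilon$. Of the four resulting pairs we keep two whose sets have the smallest Lebesgue measure, and we attach them to the words $w0$ and $w1$. Then
\[
m_n(K_{w0})+m_n(K_{w1})\leq m_n(K_w)/2.
\]

Let $Y_k$ be the union of the disjoint compact sets $K_w$ over the words of length $k\geq1$. Then $m_n(Y_k)\leq2^{-k}m_n(K)$, and the components of $Y_k$ have diameter less than $2^{-k}\varepsilon$. Hence $X=\bigcap_kY_k$ is compact, totally disconnected, and of measure zero. Write $\sigma|k$ for the first $k$ digits of $\sigma\in\Sigma$. The sets $X_\sigma=\bigcap_kK_{\sigma|k}$ partition $X$. The map $\pi$ that sends $X_\sigma$ to $\sigma$ is continuous, because each of its coordinates is locally constant.

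Fix $\sigma$. As $k\to\infty$, the functions $f_{\sigma|k}$ converge uniformly and in $L^p$ to a continuous function $f_\sigma$, and the fields $\nabla_{K_{\sigma|k}}f_{\sigma|k}$ converge in $L^p$ to a field $G_\sigma$. By summing the errors we obtain
\[
\|f_\sigma-f\|_\infty+\|f_\sigma-f\|_p+\|G_\sigma-\nabla_Kf\|_p\leq\varepsilon.
\]
A compact subset of $\R^n\setminus X_\sigma$ is disjoint from $K_{\sigma|k}$ for all large $k$. Passing to the limit in the definition of the weak gradient, we see that $f_\sigma\in W^{1,p}(\R^n\setminus X_\sigma)$, with gradient $G_\sigma$. Since $m_n(X_\sigma)=0$, we have $\nabla_{X_\sigma}f_\sigma=G_\sigma$ a.e.
\end{proof}

\section{Construction of the measure}\label{Sec measure}

In this section we fix a non-empty compact set $K$, its complement $\Omega$, and a closed ball $Q$ that contains $K$ in its interior.

Let $\B$ be the vector space of bounded functions $v\colon\R^n\to\R$ that vanish outside $Q$, are continuous at each point of $\Omega$, and satisfy $v|_\Omega\in W^{1,p}(\Omega)$. These functions are defined everywhere, and we do not identify functions that agree almost everywhere. For a finite measure $\nu$ on $K$ we consider the subspace
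\[
\B_\nu=\{v\in\B:\osc v=0\ \ \nu\text{-a.e.}\}.
\]
Clearly $\B_{\mu+\nu}=\B_\mu\cap\B_\nu$.

We fix countable dense sets $\mathcal P\subset C(Q)$ and $\mathcal S\subset W^{1,p}(\Omega)$. A \textit{box} is a set of the form
\[
U(a,b,g,r)=\big\{v\in\B:\ a<v_*\text{ and }v^*<b\text{ on }Q,\ \ \|v-g\|_{W^{1,p}(\Omega)}<r\big\},
\]
where $a,b\in\mathcal P$, $g\in\mathcal S$, and $r>0$ is rational. There are countably many boxes, and each of them is convex.

\begin{lemma}\label{Lem exhaustion}
There is a finite measure $\mu$ on $K$ such that every box that meets $\B_\mu$ also meets $\B_\nu$, for every finite measure $\nu$ on $K$.
\end{lemma}
\begin{proof}
Let $U_1,U_2,\dots$ be those boxes for which there exists a finite measure $\nu_i$ with $U_i\cap\B_{\nu_i}=\emptyset$. After multiplying $\nu_i$ by a positive constant we may assume that $\nu_i(K)\leq2^{-i}$. Put $\mu=\sum_i\nu_i$. Then $\B_\mu\subset\B_{\nu_i}$ for each $i$, so a box that meets $\B_\mu$ is not on the list.
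\end{proof}

For the rest of the section, $\mu$ is the measure of Lemma \ref{Lem exhaustion}.

\begin{lemma}\label{Lem separation}
Suppose that a box $U$ meets $\B_\mu$, and let $\varepsilon>0$. Then there exists $w\in U\cap\B_\mu$ with $\osc w<\varepsilon$ everywhere.
\end{lemma}
\begin{proof}
Consider the set
\[
\mathcal C=\{h\in C(K):\ \osc w<h\text{ on }K\text{ for some }w\in U\cap\B_\mu\}.
\]
It contains all large constants. It is convex, since $U\cap\B_\mu$ is convex and $\osc w$ depends convexly on $w$. It is open, since a positive lower semicontinuous function on $K$ has a positive minimum. Functions in $\B$ are continuous off $K$, so we only have to show that the constant $\varepsilon$ belongs to $\mathcal C$.

Suppose that it does not. By the Hahn--Banach theorem and the Riesz representation theorem, there is a non-zero finite signed measure $\nu$ on $K$ with
\begin{equation}\label{Eq separation}
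\int h\,d\nu\geq\varepsilon\,\nu(K)\qquad\text{for all }h\in\mathcal C.
\end{equation}
The set $\mathcal C$ is preserved under the addition of arbitrary non-negative continuous functions. Hence $\nu$ is non-negative, and $\nu(K)>0$.

By Lemma \ref{Lem exhaustion}, applied to $\mu+\nu$, there exists $w\in U\cap\B_\mu\cap\B_\nu$. The function $\osc w$ is bounded and upper semicontinuous, so on $K$ it is the limit of a decreasing sequence of continuous functions $h_k$. Then $h_k+1/k\in\mathcal C$, while
\[
\int(h_k+1/k)\,d\nu\longrightarrow\int\osc w\,d\nu=0.
\]
This contradicts \eqref{Eq separation}.
\end{proof}

\begin{lemma}\label{Lem shrink}
Suppose that the box $U=U(a,b,g,r)$ meets $\B_\mu$, and let $\varepsilon>0$. Then $U$ contains a box $U(a',b',g',r')$ that meets $\B_\mu$ and satisfies $r'<\varepsilon$ and $b'-a'<\varepsilon$ on $Q$.
\end{lemma}
\begin{proof}
Let $w$ be given by Lemma \ref{Lem separation}. For each $x\in Q$ we choose real numbers $s_x,t_x$ with $t_x-s_x<\varepsilon$ such that
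\[
a<s_x<w_*\leq w^*<t_x<b
\]
at the point $x$. By semicontinuity, these inequalities persist in a neighborhood of $x$ in $Q$. Gluing the constants with a finite partition of unity, we obtain $a',b'\in C(Q)$ with
\[
a<a'<w_*\leq w^*<b'<b\quad\text{and}\quad b'-a'<\varepsilon\quad\text{on }Q.
\]
By compactness and semicontinuity, the strict inequalities survive small uniform perturbations of $a'$ and $b'$. We may therefore take $a',b'\in\mathcal P$.

Finally, choose $g'\in\mathcal S$ and a rational $r'<\varepsilon$ so that the ball of $W^{1,p}(\Omega)$ with center $g'$ and radius $r'$ contains $w|_\Omega$ and lies in the ball with center $g$ and radius $r$. Then $w\in U(a',b',g',r')\subset U$.
\end{proof}

\begin{prop}\label{Prop continuous}
For each $v\in\B_\mu$ and $\varepsilon>0$ there is a continuous function $f\colon\R^n\to\R$ with $f|_\Omega\in W^{1,p}(\Omega)$ and $\|f-v\|_{W^{1,p}(\Omega)}\leq2\varepsilon$.
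\end{prop}
\begin{proof}
Since $v$ is bounded, it lies in a box $U_0$ with radius $r_0<\varepsilon$. Lemma \ref{Lem shrink} provides nested boxes $U_k=U(a_k,b_k,g_k,r_k)\subset U_{k-1}$, $k\geq1$, that meet $\B_\mu$ and satisfy $r_k<2^{-k}$ and $b_k-a_k<2^{-k}$.

Pick $v_k\in U_k$. For $j\geq k$ both $v_j$ and $v_k$ lie in $U_k$ and vanish outside $Q$, so
\[
\sup_{\R^n}|v_j-v_k|\leq2^{-k}\quad\text{and}\quad\|v_j-v_k\|_{W^{1,p}(\Omega)}\leq2^{1-k}.
\]
Thus $v_k$ converges to a function $f$, uniformly on $\R^n$ and in $W^{1,p}(\Omega)$. Moreover, $\osc v_k<2^{-k}$ everywhere, and therefore $\osc f\leq3\cdot2^{-k}$ for every $k$. Hence $f$ is continuous. The norm estimate holds because $v$ and all the functions $v_k$ belong to $U_0$.
\end{proof}

\section{Main Theorem}\label{Sec main}

We first prove Theorems \ref{Thm fibers} and \ref{Thm approx}, and then deduce the Main Theorem and its corollary.

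\begin{proof}[Proof of Theorem \ref{Thm fibers}]
The set $\mathcal G=\{(u,\nabla u):u\in W^{1,p}(\R^n)\}$ is closed in $L^p(\R^n)\times L^p(\R^n;\R^n)$. We claim that there is a pair $(f,K)$ with $(f,\nabla_Kf)\notin\mathcal G$. If $K$ is non-removable, we take any pair with $f\notin W^{1,p}(\R^n)$. If $m_n(K)>0$, we take $f\in C_c^\infty(\R^n)$ with $f(x)=x_1$ near $K$. Then $\nabla_Kf$ and $\nabla f$ differ on a set of positive measure.

We apply Proposition \ref{Prop Cantor} with $\varepsilon$ so small that $(f_\sigma,\nabla_{X_\sigma}f_\sigma)\notin\mathcal G$ for all $\sigma\in\Sigma$. If $f_\sigma$ belonged to $W^{1,p}(\R^n)$, then its gradient would equal $\nabla_{X_\sigma}f_\sigma$ a.e., because $m_n(X_\sigma)=0$. Hence $f_\sigma\notin W^{1,p}(\R^n)$, and $X_\sigma$ is non-removable. In particular $X_\sigma\neq\emptyset$, so $\pi$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm approx}]
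If $K=\emptyset$, the claim follows from (S2). Otherwise, let $\mu$ be the measure of Lemma \ref{Lem exhaustion}, and denote by $H_a,H_b,H_c$ the closures of the three sets in the statement.

We show that $H_a\subset H_c$. Let $(f,K)$ be a pair and $\varepsilon>0$. The sets $X_\sigma$ of Proposition \ref{Prop Cantor} are pairwise disjoint and $\Sigma$ is uncountable, so $\mu(X_\sigma)=0$ for some $\sigma$. The function $f_\sigma|_\Omega$ is then of type (c), and $\|f_\sigma-f\|_{W^{1,p}(\Omega)}\leq\varepsilon$.

Next, $H_c\subset H_b$. Let $E\subset K$ be compact and $\mu$-null. By (S2), each element of $W^{1,p}(\R^n\setminus E)$ is a limit in this space of functions that are smooth in $\R^n\setminus E$. If we extend these functions by zero, their discontinuities lie in $E$.

Finally, $H_b\subset H_a$. Let $v\colon\R^n\to\R$ be an extension as in (b). Truncation creates no new discontinuities, so by (S1) we may assume that $v$ is bounded. Let $\chi$ be a smooth function, supported in the interior of $Q$, that equals $1$ near $K$. Then $(1-\chi)v$ is of type (a), and $\chi v\in\B_\mu$. By Proposition \ref{Prop continuous}, we have $(\chi v)|_\Omega\in H_a$. Since $H_a$ is a vector space, $v|_\Omega\in H_a$.
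\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm main}]
Assume (i). Compact subsets of $K$ are removable, so Theorem \ref{Thm fibers} gives $m_n(K)=0$. By (i) and (S3), we have $H_a\subset W^{1,p}(\R^n)$. Let $\mu$ be the measure of Theorem \ref{Thm approx}. The inclusion $H_c\subset W^{1,p}(\R^n)$ shows that $\mu$ is a $p$-control measure, and the inclusion $H_b\subset W^{1,p}(\R^n)$ gives (iii). Thus (i) implies (ii) and (iii). It is trivial that (iii) implies (i).

If $\mu$ is a $p$-control measure, then each compact subset of $K$ that is not $p$-negligible has positive $\mu$-measure. Since $\mu$ is finite, (ii) implies (iv). The level sets of a continuous function are compact and pairwise disjoint, so (iv) implies (v).

Suppose now that (i) fails, and let $X$ and $\pi$ be as in Theorem \ref{Thm fibers}. We identify $\Sigma$ with a subset of $\R$ and extend $\pi$ to a continuous function $g\colon K\to\R$, by Tietze's theorem. For each $\sigma\in\Sigma$ the level set $g^{-1}(\sigma)$ contains the non-removable set $\pi^{-1}(\sigma)$, so it is not $p$-negligible. Hence (v) fails.

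The statement about atoms follows from Proposition \ref{Prop atoms}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor conformal}]
The compact NED sets in the plane are the $2$-negligible sets. By the Main Theorem, each of (ii) and (iii) is therefore equivalent to the $W^{1,2}$-removability of $K$.

Suppose that $K$ is $W^{1,2}$-removable, so that $m_2(K)=0$. Let $F$ be a homeomorphism of $\C$ that is conformal off $K$. For each disk $B$ we have
\[
\int_{B\setminus K}|F'|^2\leq m_2(F(B))<\infty.
\]
After multiplying by cutoff functions, we conclude that $F\in W^{1,2}_{\mathrm{loc}}(\C)$. Since $\bar\partial F=0$ a.e., Weyl's lemma shows that $F$ is entire. Being injective, it is affine.

Suppose that $K$ is not $W^{1,2}$-removable. The fibers in Theorem \ref{Thm fibers} are totally disconnected, have area zero, and are not $W^{1,2}$-removable. By Theorem \ref{Thm OpenAI}, none of them is conformally removable, and hence neither is $K$.
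\end{proof}

\section{Examples}\label{Sec examples}

\subsection{Sets of $\sigma$-finite measure and products}
If $\mathcal H^{n-1}|_K$ is $\sigma$-finite, then any finite measure with the same null sets is a $p$-control measure for $K$, for every $p$. This recovers the theorem of Besicovitch.

Now let $F\subset\R^{n-1}$ be a compact set such that $\{0\}\times F$ is not $p$-negligible, and let $A\subset\R$ be compact. Then $A\times F$ is $W^{1,p}$-removable if and only if $A$ is countable. One direction follows from the previous paragraph and the other from Theorem \ref{Thm main}(iv). For $n=p=2$ this is the Sobolev form of a theorem of Wu \cite{Wu}. It also shows that ``countable'' cannot be replaced by ``finite'' in the Main Theorem.

\subsection{A topological obstruction}
By Lemma \ref{Lem continuum}, a control measure for a planar set gives positive mass to each non-degenerate continuum in that set. The Main Theorem thus has the following consequence.

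\begin{corollary}
A compact set $K\subset\R^2$ that contains uncountably many pairwise disjoint non-degenerate continua is not $W^{1,p}$-removable for any $1\leq p<\infty$.
\end{corollary}

This applies to every Sierpi\'nski carpet, for which conformal non-removability was proved in \cite{NtaCarpet}. It also applies to every non-degenerate indecomposable continuum, since such a continuum has uncountably many disjoint composants.

\subsection{Jordan curves}
Let $\Gamma$ be a conformally non-removable Jordan curve. By Corollary \ref{Cor conformal}, it contains a conformally non-removable compact set that has harmonic measure zero from both sides of $\Gamma$. Indeed, all but countably many of the disjoint sets in that corollary have this property.

\subsection{The Sierpi\'nski gasket}
Let $K$ be the gasket of sidelength $1$, and let $V$ be the countable set of vertices of all triangles in its construction. By \cite[Corollary 1.6]{NtaDetour}, $K$ is $W^{1,p}$-removable for $p>2$. In this case a control measure can be written down.

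\begin{prop}
If $p>2$, then every finite measure on $K$ with an atom at each point of $V$ is a $p$-control measure.
\end{prop}
\begin{proof}
Let $E\subset K\setminus V$ be compact and $f\in W^{1,p}(\R^2\setminus E)$. We take $f$ to be continuous on $\R^2\setminus E$ and put $\alpha=1-2/p$. The components of $\R^2\setminus K$ are equilateral triangles and the exterior of one such triangle. By Morrey's inequality, $f$ is $\alpha$-H\"older continuous on each of them, with a common constant. Below, $C$ denotes constants that depend only on $f$ and $p$.

Let $T$ be one of the $3^k$ closed triangles of sidelength $2^{-k}$ that remain after $k$ steps of the construction. Each side of $T$ lies in the boundary of a single complementary component, and $f$ is continuous at the vertices. So the values of $f$ at the vertices of $T$ differ by at most $C2^{-k\alpha}$. Each triangle shares a vertex with its parent. Summing a geometric series, we obtain
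\begin{equation}\label{Eq gasket}
|f(x)-f(v)|\leq C2^{-k\alpha}
\end{equation}
for every vertex $v$ of $T$ and every $x\in T\setminus K$.

Let $\Omega'$ be the unbounded component, or a component removed in the first $k$ steps. If $\overline{\Omega'}$ meets $T$, then it contains a vertex of $T$. Hence \eqref{Eq gasket} also holds for the points $x\in\Omega'$ within distance $2^{-k}$ of $T$.

A point $z\in K$ lies in at most two of the triangles $T$, and if there are two, then $z$ is their common vertex. It follows that the oscillation of $f|_{\R^2\setminus K}$ in a small neighborhood of $z$ is at most $C2^{-k\alpha}$. As $k$ is arbitrary, $f|_{\R^2\setminus K}$ extends continuously to the plane. Since $K$ is removable and has area zero, $f\in W^{1,p}(\R^2)$. Thus $E$ is $p$-negligible.
\end{proof}

For $p\leq2$ atoms are of no use, by Proposition \ref{Prop atoms}, and indeed $K$ is then non-removable \cite{NtaGasket}. By Theorem \ref{Thm fibers}, it contains continuum many disjoint non-removable sets. Yet every disjoint family of non-degenerate continua in $K$ is countable, because each such continuum meets $V$. This shows that the sets in Theorem \ref{Thm main}(iv) cannot be required to be connected.

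\section{Concluding Remarks}\label{Sec concluding}

The Main Theorem reduces removability to negligibility, but it is not a geometric test that can be run scale by scale. Some limitation of this kind is unavoidable. Bishop \cite{BiHard} proved that the conformally removable sets do not form a Borel subset of the space of compact sets with the Hausdorff metric.

The assumption $p<\infty$ is needed for \eqref{Eq tail} and for the facts (S1) and (S2). We make no claim about $p=\infty$.

Finally, the measure of Lemma \ref{Lem exhaustion} is obtained by exhaustion and is not explicit. It would be interesting to identify control measures for other sets that are known to be removable, such as boundaries of H\"older domains. By Theorem \ref{Thm main}, any removability problem for continuous Sobolev functions that has a positive answer can be settled by exhibiting such a measure.

\end{document}
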